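# Stretch Below 3 at a Doubly Exponentially Small Distance from Quadratic Runtime

Claude

*Autonomous unpublished manuscript*

## Abstract

Cohen and Zwick computed a 3-approximation of all distances in a weighted undirected graph in $\widetilde O(n^2)$ time, and no smaller constant stretch is known in that time. The published algorithms for stretch $3-\varepsilon$ take $n^{2+\Theta(\varepsilon)}$ time, even with fast matrix multiplication.

We compute stretch $3-\varepsilon$, for arbitrary nonnegative weights, in expected time
$$\widetilde O\Big(n^{2+2^{-2^{\Omega(1/\varepsilon)}}}\Big).$$
Thus $n^{2+\gamma}$ time gives stretch $3-\Omega(1/\log\log(1/\gamma))$, in place of $3-\Theta(\gamma)$. We also show that one fixed stretch below 3 works for every $\gamma>0$, provided that an $N\times N$ by $N\times N^\kappa$ Boolean product takes $N^{\kappa+1+o(1)}$ time for some constant $\kappa$.

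The main tool is an algorithm that approximates the neighborhoods of $n$ vertex sets at once, far faster than any spanner allows. It replaces each set by a low-rank function derived from a short random walk, and uses rectangular matrix multiplication to find the few edges that must be inspected.

## 1 Introduction

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, nonnegative weights and distance function $\delta$. An $\alpha$-APASP (all-pairs approximate shortest paths) is a table $d$ with $\delta(u,v)\le d[u,v]\le\alpha\,\delta(u,v)$ for all $u,v$.

A 3-APASP can be computed in $\widetilde O(n^2)$ time [CZ01], while stretch below 2 is as hard as Boolean matrix multiplication [DHZ00]. Saggi and Sapir [SS26] recently reached stretch 2 in $\widetilde O(n^{2.172})$ time for polynomial integer weights. Their opening question, also raised in [RS25], is the following.

**Question 1.** Which is the least stretch that can be computed for weighted graphs in $\widetilde O(n^2)$ time?

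It is not known whether the answer is below 3. Progress has come through tradeoffs between stretch and runtime [BK10, Kav12, AR21, RS25]. In all of them, lowering the stretch from 3 by $\varepsilon$ raises the exponent from 2 by $\Omega(\varepsilon)$.

This linear price has a natural source. We will see that stretch $3-\varepsilon$ requires approximating the neighborhoods of $n$ vertex sets to within radius $O(1/\varepsilon)$. Doing so on a spanner costs $n^{1+\Omega(\varepsilon)}$ time per set, because there are graphs of girth $\Theta(1/\varepsilon)$ with that many edges.

**Question 2.** Does stretch $3-\varepsilon$ require $n^{2+\Omega(\varepsilon)}$ time?

We show that it does not, by a doubly exponential margin.

### 1.1 Our Results

**Theorem 1.1.** There is an absolute constant $c_0>0$ such that, for every fixed integer $k\ge1$, a $(3-c_0/k)$-APASP of an undirected graph with nonnegative weights can be computed in expected time $\widetilde O\big(n^{2+2^{-2^k}}\big)$.

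The output is always correct, and the runtime does not depend on the range of the weights.

| Stretch | Exponent of $n$ on dense graphs | Source |
|---|---|---|
| $3$ | $2$ | [CZ01] |
| $3-\varepsilon$ | $2+\varepsilon/2$ | [AR21] |
| $3-\varepsilon$ | $2+(1/4-o(1))\varepsilon$ | [RS25], as updated in [SS26] |
| $3-\varepsilon$ | $2+2^{-2^{\Omega(1/\varepsilon)}}$ | Theorem 1.1 |

*Table 1: The tradeoff as $\varepsilon\to0$.*

For an unweighted graph $H$, let $\mathrm{ball}(T,\rho)$ be the set of vertices within distance $\rho$ of a set $T$. Call $T'$ an **$\ell$-dilation** of $T$ if
$$\mathrm{ball}(T,1)\subseteq T'\subseteq \mathrm{ball}(T,\ell).$$
Computing 1-dilations of $n$ sets is Boolean matrix multiplication. Spanners give $\ell$-dilations of $n$ sets in $n^{2+\Theta(1/\ell)}$ time. Theorem 1.1 rests on the following improvement.

**Theorem 1.2.** For every fixed $k\ge1$, given an unweighted undirected graph on $n$ vertices and $n$ vertex sets, we can compute $\ell$-dilations of all the sets, with $\ell=10^7(k+3)$, in expected time $\widetilde O\big(n^{2+2^{-2^k}}\big)$.

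We do not settle Question 1, since our exponent stays above 2 for every fixed stretch below 3. We have also not optimized $c_0$, which is tiny. The remaining gap would close under a hypothesis on rectangular products that follows from $\omega=2$.

**Theorem 1.3.** Suppose that, for some constant $\kappa\ge1$, the Boolean product of an $N\times N$ matrix and an $N\times N^\kappa$ matrix can be computed in $N^{\kappa+1+o(1)}$ time. Then there is a constant $\alpha<3$ such that, for every $\gamma>0$, an $\alpha$-APASP can be computed in expected time $\widetilde O(n^{2+\gamma})$.

The hypothesis is known up to an additive $1/(4\kappa)$ in the exponent [Uzn26].

### 1.2 Related Results

Baswana and Kavitha [BK10] and Berman and Kasiviswanathan [BeK07] obtain, in $\widetilde O(n^2)$ time, estimates of at most twice the distance plus the heaviest edge of a shortest path. We build on this result.

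For unweighted graphs, stretch 2 now takes $n^{2+o(1)}$ time, by combining [DFK+24] with the new rectangular bounds; see [SS26], and also [GS26]. Saha, Xu and Ye [SXY26] advance many breadth-first searches together using matrix products and a graph decomposition. Their searches are exact, and their decomposition is of a different kind.

Several of our ingredients come from elsewhere.

- The dichotomy between few large eigenvalues and small poorly expanding sets is due to Arora, Barak and Steurer [ABS15]. We use it with polynomially small eigenvalues.
- Testing a group of candidates through one entry of a matrix product follows Valiant [Val15].
- The estimator in Lemma 4.1 is the usual column sampling estimator [DKM06].
- Section 6 combines pivots [TZ05] with ball growing [Awe85, PS89].
- The treatment of weight scales follows [KS97].

### 1.3 Organization

Section 2 collects tools and Section 3 outlines the argument. Section 4 computes dilations in special graphs, called pieces, and Section 5 cuts a graph into pieces. Section 6 proves Theorem 1.2, and Section 7 proves Theorems 1.1 and 1.3. Section 8 lists open problems.

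## 2 Toolkit

### 2.1 Basic Graph Notions

For a vertex set $X$ in an unweighted graph, $\mathrm{vol}(X)$ is the sum of its degrees, $e(X)$ is the number of edges inside it, and $1_X$ is its indicator function.

We fix $k$ and put $\gamma=2^{-2^k}$. Constants in runtimes may depend on $k$. We assume that $n$ is large in terms of $k$, and solve smaller instances by brute force. Edge weights can be added, compared, scaled and rounded to powers of two in constant time.

### 2.2 Random Walks

Let $C$ be a graph with $m$ edges and no isolated vertices. Define
$$(Pf)(x)=\frac1{\deg x}\sum_{y\sim x}f(y),\qquad \langle f,h\rangle=\sum_x\deg(x)f(x)h(x).$$
Norms refer to this inner product. The operator $P$ is self-adjoint, has eigenvalues in $[-1,1]$, and fixes the constant function $1$, for which $\|1\|^2=2m$. Put
$$\mathrm{col}_s(x)=\Big\|P^s\frac{1_x}{\deg x}\Big\|^2=\sum_y\frac{P^s(x,y)^2}{\deg y}.$$
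The functions $1_x/\sqrt{\deg x}$ form an orthonormal basis, so
$$\operatorname{tr}P^{2s}=\sum_x\deg(x)\,\mathrm{col}_s(x).\tag{1}$$

**Observation 2.1.** For constant $s$, all values $\mathrm{col}_s(x)$ can be estimated within a factor of 2 in $\widetilde O(m)$ time, with failure probability at most $n^{-20}$.

*Proof.* They are the squared Euclidean row norms of $P^s\,\mathrm{diag}(\deg)^{-1/2}$. Apply this matrix to $O(\log n)$ random sign vectors [Ach03]. ∎

We describe computations with $P$ in exact arithmetic. Each is a composition of polynomially many contractions, so $O(\log n)$ bits per entry give any inverse-polynomial accuracy. Rounding affects only constant factors in the runtime analysis. The approximation guarantees do not depend on the accuracy.

### 2.3 Matrix Multiplications

Let $\omega(a,b,c)$ be the exponent of multiplying $n^a\times n^b$ by $n^b\times n^c$ matrices. It is symmetric in its arguments. The following bound extends the method of [OAI26].

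**Theorem 2.2** ([Uzn26]; see also [ABZ26]). If $a\ge b\ge c\ge0$ and $c\le ab/(a+b)$, then $\omega(a,b,c)=a+b$.

Write $\psi(b)=b^2/(1+b)$, which is increasing in $b$.

**Lemma 2.3.** Fix $b\in(0,1]$ and let $R=O(n^b)$. An $R\times q$ matrix and a $q\times n$ matrix with $O(\log n)$-bit integer entries can be multiplied in time $O\big(n^{1+\gamma}(R+q\,n^{\psi(b)})\big)$.

*Proof.* After splitting the rows into $O(1)$ blocks, assume $R\le n^b$. If $R\le n^{\gamma/2}$, multiply naively. Otherwise choose $\beta\le b$ from a fixed finite grid with $R\le n^\beta\le Rn^{\gamma/2}$.

Cut the inner dimension into blocks of width $n^{\beta/(1+\beta)}$. By Theorem 2.2 each block costs $n^{1+\beta+o(1)}$. The total is $n^{1+o(1)}(n^\beta+q\,n^{\psi(\beta)})$. ∎

### 2.4 A Useful Approximation

**Theorem 2.4** ([BK10, BeK07]). In expected $\widetilde O(n^2)$ time one can compute a symmetric table $d_0$ with
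$$\delta(u,v)\le d_0[u,v]\le2\delta(u,v)+W_1,$$
where $W_1$ is the weight of the heaviest edge on some shortest path from $u$ to $v$. In particular, $d_0\le3\delta$.

## 3 Overview

### 3.1 From Distances to Dilations

Theorem 2.4 already gives stretch $3-\varepsilon$ unless one edge carries almost the whole distance. In that case the path consists of a short part, a heavy edge and another short part. We can afford to lengthen the short parts by a large factor. Each of them is therefore crossed by one dilation, in a graph that joins nearby vertices.

### 3.2 A Polynomial Saving Is Enough

Suppose that a graph has $ng$ edges. We must process each set in about $n$ time, which is a saving of a factor $g$.

If balls of constant radius are small, the graph has a sparser spanner. Otherwise we contract vertices to nearby pivots, which leaves $ng$ edges on only $n/g^{102}$ vertices. We can then spend a large power of $g$ per vertex. We still cannot look at every edge.

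### 3.3 Finding the Rare Edges

Short random walks find the vertices that have many short paths to $T$. The difficulty is a vertex $v$ that has one neighbor in $T$ and is otherwise far from it.

The function $a=P^{2t}1_T$ is noticeably positive on almost all of $T$, and is tiny on most neighbors of such a vertex $v$. So the sum of $a$ over a group of $g$ neighbors of $v$ reveals whether the group deserves inspection.

If $P$ has few large eigenvalues, then $a$ is close to a function $\tilde a$ in a fixed space of low dimension. The group sums of $\tilde a$, for all sets together, form one thin matrix product. Since we also compute $\tilde a$ itself, we can locate the places where it is misleading and treat them directly.

### 3.4 Why the Gain Is Doubly Exponential

If $P$ has many large eigenvalues, we cut out a small dense subgraph and recurse on it. By Lemma 2.3, a graph of size $n^b$ needs its rank to be smaller than its size by a factor of only about $n^{b^2}$. When this fails, the subgraph we find has size about $n^{b^2}$.

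The exponent is therefore squared at each level, and after $L=k+3$ levels ordinary multiplication is cheap enough. Each level may lose a factor $g^{1/L}$ in degree. This forces walks of length $O(L)$, and determines the radius.

## 4 Warm Up: Dilating Inside One Piece

In Sections 4 and 5, $g$ is an integer with $n^\gamma\le g\le n$. Put
$$L=k+3,\qquad t=100L,\qquad \eta=g^{-1/(5L)},$$
$$b_0=1,\qquad b_{i+1}=\tfrac32\psi(b_i),\qquad M_i=n^{b_{i+1}},\qquad s_i=\Big\lceil\frac{\log M_i}{\log\eta^{-2}}\Big\rceil .$$
Each $s_i$ is bounded by a constant, and $M_i\le\eta^{-2s_i}\le gM_i$.

Call level $i$ **final** if $n^{\psi(b_i)}\le g^{100}$. We have $b_3<1/3$ and $\frac32b_{i+1}\le(\frac32b_i)^2$. Hence $b_L\le\gamma$, and level $L$ is final. At a level that is not final,
$$M_i\ge g^{150}\qquad\text{and}\qquad M_i^{5/6}\ge g^{25}n^{\psi(b_i)}.\tag{2}$$

A graph $C$ with $m$ edges is a **piece of level $i$** if

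1. its minimum degree is at least $g^{101}$, and $m\le g\,n^{b_i}$; and
2. either level $i$ is final, or $\operatorname{tr}P^{2s_i}\le 8m/M_i$.

**Lemma 4.1.** Let $C$ be a piece of a level $i$ that is not final. In $O(mn/g)$ time we can draw vertices $z_1,\dots,z_q$ and functions $\phi_1,\dots,\phi_q$ on $V(C)$, with
$$q\le\frac{16m}{g^{17}n^{\psi(b_i)}},$$
such that for every fixed set $T$, the function $\tilde a=\sum_{j:\,z_j\in T}\phi_j$ satisfies
$$\mathbb E\,\|\tilde a-P^{2t}1_T\|^2\le 8m/g^8 .$$

*Proof.* Write $M=M_i$, $s=s_i$ and $K=\lfloor\eta^{-1/4}\rfloor$. Define
$$\chi(y)=\big(1-(1-y)^K\big)^s,\qquad F=P^{2t}\chi(P^2).$$
For $y\in[0,1]$ we have $0\le\chi(y)\le\min\{1,(Ky)^s\}$ and $1-\chi(y)\le se^{-Ky}$.

Since $K\ge\frac12g^{1/(20L)}$, the operator norm satisfies
$$\|F-P^{2t}\|\le\max_y\,s\,y^te^{-Ky}\le s\Big(\frac t{eK}\Big)^t\le s\,t^tg^{-5}\le g^{-4}.$$
By (2), $K^s\le(gM)^{1/8}\le M^{1/6}$. Therefore
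$$\operatorname{tr}F^2\le K^s\operatorname{tr}P^{2s}\le 8m/M^{5/6}.$$

Let $q=\lceil 8mg^8/M^{5/6}\rceil$. As $\operatorname{tr}P^{2s}\ge1$, we have $8m\ge M$. So rounding up costs at most a factor of 2, and (2) gives the stated bound on $q$.

Draw the $z_j$ independently, choosing $z$ with probability $\deg(z)/2m$, and let
$$\phi_j=\frac{2m}{q\deg z_j}\,F1_{z_j}.$$
Then $\mathbb E\,\tilde a=F1_T$, and by independence
$$\mathbb E\,\|\tilde a-F1_T\|^2\le\frac{2m}q\sum_z\frac{\|F1_z\|^2}{\deg z}=\frac{2m}q\operatorname{tr}F^2\le\frac{2m}{g^8}.$$
Also $\|F1_T-P^{2t}1_T\|^2\le2m/g^8$. These two bounds give the claimed error.

Each $\phi_j$ needs $2t+2Ks=O(g)$ applications of $P$. Since $m\le gn$, we have $q=O(n/g^{16})$. The total time is $O(qgm)=O(mn/g)$. ∎

**Algorithm 1: Dilate_in_piece**

*Input:* a piece $C$ of level $i$ and $n$ subsets of $V(C)$.

If level $i$ is final, multiply the adjacency matrix of $C$ by the indicator vectors of the sets, and return the exact balls of radius 1. Otherwise:

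1. Split the neighbors of each vertex $v$ into $\lceil\deg(v)/g\rceil$ *groups* of size at most $g$. Call $v$ the *owner* of these groups.
2. Apply Lemma 4.1 and round the $\phi_j$ to $O(\log n)$ bits. Form a matrix with one column per $j$. It has one row per vertex $x$, holding $\phi_j(x)$, and one row per group, holding the sum of $\phi_j$ over the group.
3. Multiply it exactly by the $q\times n$ matrix that records which $z_j$ lie in which set. For every set this gives all values of $\tilde a$ and all its group sums.
4. For each set $T$:
   - (a) From each vertex $v$, run $g^4$ independent random walks of length $2t+1$. *Mark* $v$ if one of them ends in $T$.
   - (b) Call $x$ *exceptional* if $\tilde a(x)<-g^{-3}$, or if $x\in T$ and $\tilde a(x)<2g^{-2}$.
   - (c) Call a group *suspicious* if it contains an exceptional vertex, or if its owner is unmarked and its sum is at least $g^{-2}$.
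   - (d) Scan each suspicious group, and mark its owner if the group meets $T$.
   - (e) Return $T$ together with the marked vertices.

### 4.1 Proof of Approximation

**Lemma 4.2.** For every outcome of its random choices, Algorithm 1 returns $(2t+1)$-dilations in $C$.

*Proof.* The final case is exact. In the other case, every marked vertex has a walk of length at most $2t+1$ to $T$.

Suppose that $v$ has a neighbor $x\in T$ and is not marked in step (a). Consider the group of $v$ that contains $x$. If it has no exceptional vertex, its sum is at least
$$2g^{-2}-(g-1)g^{-3}\ge g^{-2}.$$
So the group is suspicious in either case, and step (d) marks $v$. ∎

### 4.2 Running Time

**Lemma 4.3.** On a piece with $m$ edges, Algorithm 1 takes expected time $\widetilde O(n^{1+\gamma}m/g)$.

*Proof.* The piece has at most $2m/g^{101}$ vertices and at most $4m/g$ groups. Both numbers are $O(n^{b_i})$. At a final level, Lemma 2.3 gives time $O(n^{1+\gamma}|V(C)|\,g^{100})$, which is within the bound.

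At any other level, steps 1–3 are within the bound by Lemmas 4.1 and 2.3. It remains to show that step 4 takes expected time $O(m/g)$ per set. The walks cost $O(|V(C)|\,g^4)$. Fix $T$ and put $a=P^{2t}1_T\ge0$.

*Exceptional vertices.* Let $X=\{x\in T: a(x)\le3g^{-2}\}$. By nonnegativity and Cauchy–Schwarz,
$$3g^{-2}\,\mathrm{vol}(X)\ \ge\ \langle1_X,P^{2t}1_X\rangle\ =\ \|P^t1_X\|^2\ \ge\ \frac{\langle P^t1_X,1\rangle^2}{2m}\ =\ \frac{\mathrm{vol}(X)^2}{2m}.$$
Thus $\mathrm{vol}(X)\le6m/g^2$.

Every exceptional vertex outside $X$ has $|\tilde a(x)-a(x)|\ge g^{-3}$. By Lemma 4.1, these vertices have expected volume at most $8m/g^2$. A vertex $x$ lies in $\deg x$ groups. So in expectation at most $14m/g^2$ groups contain an exceptional vertex, and we can list them from stored membership lists.

*Groups with a large sum.* Let $U$ be the set of vertices left unmarked by step (a). A walk from $v$ ends in $T$ with probability $p=(Pa)(v)$. Hence
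$$\mathbb E\big[1_U(v)\,(Pa)(v)\big]=p(1-p)^{g^4}\le g^{-4}.$$
Moreover,
$$\sum_{v\in U}\sum_{x\sim v}|\tilde a(x)|\ \le\ \sum_{v\in U}\deg(v)(Pa)(v)+\sqrt{2m}\,\|\tilde a-a\|.$$
The right side has expectation at most $2m/g^4+4m/g^4$. So in expectation at most $6m/g^2$ groups owned by $U$ have sum at least $g^{-2}$.

Altogether we expect at most $20m/g^2$ suspicious groups, and scanning one costs $O(g)$. ∎

## 5 Cutting a Graph into Pieces

The next lemma is a form of the argument in [ABS15].

**Lemma 5.1.** Let $C$ have minimum degree at least $\Delta$, and let $s$ be a constant with $\eta^{2s}\le1/M$. Given $x$ with $\mathrm{col}_s(x)\ge1/M$, we can find in $\widetilde O(|E(C)|)$ time a nonempty set $X$ with
$$\mathrm{vol}(X)\le32M/\eta^2\qquad\text{and}\qquad e(X)\ge\eta^4\Delta|X|/64 .$$

*Proof.* Let $f_j=P^j1_x/\deg x$. These functions are nonnegative and $\langle f_j,1\rangle=1$. Their norms do not increase, $\|f_0\|^2\le1$, and $\|f_s\|^2\ge1/M\ge\eta^{2s}$. So some $j<s$ has $\|f_{j+1}\|\ge\eta\|f_j\|$.

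Put $h=f_j+f_{j+1}$. Then $\langle h,1\rangle=2$ and $1/M\le\|h\|^2\le4\|f_j\|^2$. Also
$$\langle h,Ph\rangle\ge2\|f_{j+1}\|^2\ge\tfrac12\eta^2\|h\|^2 .$$

Let $\tau=\eta^2/(16M)$, and obtain $h'$ from $h$ by setting all values below $\tau$ to zero. The support of $h'$ has volume at most $2/\tau=32M/\eta^2$. We have
$$\langle h,Ph\rangle-\langle h',Ph'\rangle=\langle h-h',P(h+h')\rangle\le4\tau\le\tfrac14\eta^2\|h\|^2 .$$
Hence $h'\ne0$ and $\langle h',Ph'\rangle\ge\frac14\eta^2\|h'\|^2$.

For an ordered adjacent pair $(y,z)$, let $\min$ and $\max$ be the smaller and larger of $h'(y),h'(z)$. Summing over these pairs, we have $\langle h',Ph'\rangle=\sum\min\cdot\max$ and $\sum\max^2\le2\|h'\|^2$. Cauchy–Schwarz gives
$$\sum{\min}^2\ge\eta^4\|h'\|^2/32 .$$

For $X_\theta=\{y:h'(y)^2>\theta\}$,
$$\int_0^\infty2e(X_\theta)\,d\theta=\sum{\min}^2,\qquad\int_0^\infty\mathrm{vol}(X_\theta)\,d\theta=\|h'\|^2 .$$
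So some nonempty level set has $e(X)\ge\eta^4\mathrm{vol}(X)/64\ge\eta^4\Delta|X|/64$. We find it by sorting. ∎

Put $\Delta_i=g^{102-i/L}$ for $0\le i\le L$.

**Algorithm 2: Decompose$(C,i)$**

Repeat the following steps.

1. While a vertex has degree below $\Delta_i$, delete it and *discard* its edges.
2. If $C$ is empty, stop. If level $i$ is final, output $C$ and stop.
3. Let $x$ have the largest estimate of $\mathrm{col}_{s_i}$ (Observation 2.1), and compute $\mathrm{col}_{s_i}(x)$. If it is below $1/M_i$, output $C$ and stop.
4. Find $X$ by Lemma 5.1. Call Decompose$(C[X],i+1)$, and delete the edges of $C[X]$ from $C$.

**Lemma 5.2.** Let $Q$ have at most $n/g^{102}$ vertices and at most $ng$ edges. In $\widetilde O(n^2)$ time we can partition all but $3n$ of its edges into subgraphs that, with probability at least $1-n^{-10}$, are all pieces.

*Proof.* Run Decompose$(Q,0)$, and let $m=|E(Q)|$. The recursion depth is at most $L$, because level $L$ is final.

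A graph passed to level $i+1$ has at most $32M_i/\eta^2\le g\,n^{b_{i+1}}$ edges. It also satisfies
$$e(X)\ \ge\ \frac{\eta^4\Delta_i}{64}\,|X|\ =\ \frac{g^{1/(5L)}}{64}\,\Delta_{i+1}|X|\ \ge\ 2L\,\Delta_{i+1}|X|.\tag{3}$$

Every output graph has minimum degree at least $g^{101}$. Suppose it is output in step 3 and the estimates are accurate. Then all its vertices have $\mathrm{col}_{s_i}\le4/M_i$, and (1) gives the trace condition. So it is a piece.

The call at level 0 discards at most $\Delta_0|V(Q)|\le n$ edges. By (3), each deeper call discards, in its own step 1, at most a $1/(2L)$ fraction of its input. The inputs at any one level are edge-disjoint. So at most $n+m/2$ edges are discarded in all. Repeating the procedure on the discarded edges $O(\log n)$ times leaves at most $3n$.

In a call whose input has $m'\le ng$ edges, an iteration costs $\widetilde O(m')$, apart from recursion. By (3), each iteration but the last removes at least $g^{101}$ edges. The call therefore costs $\widetilde O(m'(1+n/g^{100}))=\widetilde O(m'n/g)$. Summing over calls, levels and repetitions gives $\widetilde O(n^2)$. ∎

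**Corollary 5.3.** In such a graph $Q$, we can compute $(2t+1)$-dilations of $n$ sets in expected time $\widetilde O(n^{2+\gamma})$.

*Proof.* Restrict the sets to each piece and run Algorithm 1. Scan the at most $3n$ remaining edges once per set. Return the union of each set with all its results.

Lemma 4.2 gives correctness. The pieces have at most $ng$ edges in total, so Lemma 4.3 gives the runtime. If an estimate fails, the output is still correct and the time is $O(n^6)$, which adds a negligible amount in expectation. ∎

## 6 Dilation in General Graphs

Let $H=(V,E)$ be the graph of Theorem 1.2. Put $r=103$ and $J=\lceil\log_2n\rceil$.

Let $S_0=V$. For $j<J$, form $S_{j+1}$ by keeping each vertex of $S_j$ with probability $1/2$, and let $S_{J+1}=\varnothing$. Put $V_j=\mathrm{ball}(S_j,r+1)$, and let the pivot $p_j(x)$ of $x\in V_j$ be a nearest vertex of $S_j$.

Let $E_j$ consist of the edges with both ends in $V_j$ but not both in $V_{j+1}$. The sets $E_0,\dots,E_J$ partition $E$. For a large constant $c$, define
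$$g_j=\big\lceil(c\,2^j\log n)^{1/r}\big\rceil .$$

**Lemma 6.1.** In expected $\widetilde O(n^2)$ time we can choose the samples, and subsets $E'_j\subseteq E_j$, such that

- $|S_j|\le cn\log n/2^j$ and $|E'_j|\le ng_j$; and
- the ends of every edge of $E_j$ are joined by a path of at most $2r$ edges of $E'_j$.

*Proof.* With high probability the bound on $|S_j|$ holds, and every ball of radius $r$ that misses $S_{j+1}$ has at most $g_j^r$ vertices. Both ends of an edge of $E_j$ are farther than $r$ from $S_{j+1}$. So all balls of radius $r$ in $(V,E_j)$ have at most $g_j^r$ vertices.

In $(V,E_j)$, repeatedly take a remaining vertex $z$. Find the least $\rho\ge0$ with
$$|\mathrm{ball}(z,\rho+1)|\le g_j\,|\mathrm{ball}(z,\rho)|$$
in the remaining graph. Then $\rho<r$. Add a breadth-first tree of the larger ball to $E'_j$, and delete the smaller ball.

This adds at most $g_j$ edges per deleted vertex and takes linear time. When an edge is deleted, both its ends lie in the current tree, whose depth is at most $r$. If a size bound fails, or some $\rho$ reaches $r$, we resample. ∎

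**Algorithm 3: Dilate$(H,T_1,\dots,T_n)$**

For each $j=0,\dots,J$:

1. Let $Q_j$ be the simple graph on $S_j$ with an edge $\{p_j(x),p_j(y)\}$ for each $\{x,y\}\in E'_j$ whose ends have different pivots.
2. Put $A_u=p_j(T_u\cap V_j)$ for $u=1,\dots,n$.
3. Repeat $2r$ times: replace every $A_u$ by a $(2t+1)$-dilation in $Q_j$. Scan all edges of $Q_j$ if $g_j<n^\gamma$, and use Corollary 5.3 with $g=g_j$ otherwise.
4. Add to $T'_u$ every $v\in V_j$ with $p_j(v)\in A_u$.

Return the sets $T'_u$.

### 6.1 Proof of Approximation

Level 0 puts $T_u$ into $T'_u$. Let $x\in T_u$ and $\{x,v\}\in E_j$. By Lemma 6.1, the pivots $p_j(x)$ and $p_j(v)$ are within distance $2r$ in $Q_j$. So $v$ is added at level $j$.

Conversely, the ends of an edge of $Q_j$ are within distance $2r+3$ in $H$. Hence every vertex of $T'_u$ is within distance
$$2(r+1)+2r(2t+1)(2r+3)\le10^7L$$
of $T_u$.

### 6.2 Running Time

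If $g_j<n^\gamma$, each round of step 3 costs $O(n^{2+\gamma})$. Otherwise
$$|S_j|=O(n\log^2n/g_j^{103})\le n/g_j^{102},$$
and $Q_j$ has at most $ng_j$ edges, so Corollary 5.3 applies. There are $O(\log n)$ rounds in total. This proves Theorem 1.2. ∎

## 7 $(3-\varepsilon)$-APASP

Let $\ell=10^7(k+3)$ and $\varepsilon=1/(112\ell)$. A *scale* is a number $B=2^j$ with $j\in\mathbb Z$.

The *cells* at scale $B$ are the components formed by the edges of weight at most $\varepsilon B/n$. Each has diameter at most $\varepsilon B$. Choose a representative in each cell, and write $\bar u$ for the representative of the cell of $u$. A cell is *active* if an edge of weight at most $B$ leaves it. Let $V_B$ be the set of representatives of active cells.

**Algorithm 4: Weighted-APASP$(G)$**

1. Compute $d_0$ by Theorem 2.4, and set $d\gets d_0$.
2. For each scale $B$ with $V_B\neq\varnothing$:
   - (a) Let $H_B$ be the unweighted graph on $V_B$ joining $\bar x,\bar y$ when $d_0[\bar x,\bar y]\le12\varepsilon B$.
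   - (b) For $\bar x\in V_B$, let $T_{\bar x}$ contain each $\bar y\ne\bar x$ whose cell is joined to the cell of $\bar x$ by an edge of weight in $(B/2,B]$.
   - (c) Compute $\ell$-dilations $T'_{\bar x}$ of these sets in $H_B$.
   - (d) For $\bar v\in V_B$, put $U_{\bar v}=\{\bar x:\bar v\in T'_{\bar x}\}$. Compute $\ell$-dilations $U'_{\bar v}$ of these sets in $H_B$.
3. For each pair $u,v$ and each scale $B$ between $d_0[u,v]/6$ and $2d_0[u,v]$: if $\bar u,\bar v\in V_B$ and $\bar u\in U'_{\bar v}$, set $d[u,v]\gets\min\{d[u,v],5B/4\}$.

### 7.1 Proof of Approximation

**Lemma 7.1.** The output satisfies $d[u,v]\ge\delta(u,v)$.

*Proof.* Suppose that $\bar u\in U'_{\bar v}$. Then there are $\bar x$ and $\bar y\in T_{\bar x}$ such that, in $H_B$, $\bar x$ is within $\ell$ steps of $\bar u$ and $\bar y$ is within $\ell$ steps of $\bar v$.

Each step spans distance at most $12\varepsilon B$ in $G$. Adding the edge between the cells of $\bar x$ and $\bar y$, and four moves inside cells, gives
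$$\delta(u,v)\le B+24\ell\varepsilon B+4\varepsilon B\le5B/4 .\qquad∎$$

**Lemma 7.2.** The output satisfies $d[u,v]\le(3-\varepsilon)\delta(u,v)$.

*Proof.* Write $\delta=\delta(u,v)$. We may assume $0<\delta<\infty$. Take the shortest path from Theorem 2.4. If $W_1\le(1-\varepsilon)\delta$, then $d_0$ already satisfies the bound.

Otherwise let $(x,y)$ be the heaviest edge, with $x$ nearer to $u$. Choose the scale with $B/2<W_1\le B$. Then
$$d_0[u,v]/6\le B\le2d_0[u,v],$$
and the rest of the path has length less than $\varepsilon\delta\le2\varepsilon B$.

Since $\delta(x,y)=W_1>\varepsilon B$, the cells of $x$ and $y$ differ. The path uses only edges of weight at most $B$, so every cell that it meets is active.

We have $\delta(\bar u,\bar x)\le4\varepsilon B$, and hence $d_0[\bar u,\bar x]\le12\varepsilon B$. So $\bar u,\bar x$ are equal or adjacent in $H_B$. The same holds for $\bar y,\bar v$.

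As $\bar y\in T_{\bar x}$, we get in turn $\bar v\in T'_{\bar x}$, then $\bar x\in U_{\bar v}$, and then $\bar u\in U'_{\bar v}$. Step 3 gives
$$d[u,v]\le5B/4<\tfrac52W_1\le\tfrac52\delta .\qquad∎$$

### 7.2 Running Time

The cells of all scales form a laminar family, so there are fewer than $2n$ distinct ones. Suppose that the lightest edge leaving one of them has weight $w^*$. Then it is an active cell only at scales with $\varepsilon B/n<w^*\le B$, of which there are $O(\log n)$. Hence
$$\sum_B|V_B|=O(n\log n).$$

A minimum spanning forest lists the relevant scales, and gives the representatives of all vertices in $O(n)$ time per scale. Each edge of $G$ enters step 2(b) at one scale only. Step 3 examines $O(1)$ scales per pair.

By Theorem 1.2, the rest of step 2 takes expected time
$$\sum_B\widetilde O\big(|V_B|^{2+\gamma}\big)=\widetilde O(n^{2+\gamma}).$$
Since $\varepsilon=\Omega(1/k)$, this proves Theorem 1.1. ∎

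**Proof of Theorem 1.3.** The relation between $L$ and $\gamma$ was used only to make level $L$ final. Choose $L\ge1$ with $b_L\le1/\kappa$, independently of $\gamma$, and declare level $L$ final.

A piece of this level with $m$ edges has $N\le2m/g^{101}\le n^{1/\kappa}$ vertices. Split the $n$ sets into batches of $N^\kappa$ and use the assumed Boolean product. This gives their exact neighborhoods in $nN^{1+o(1)}$ time, which is within the bound of Lemma 4.3.

The rest of the analysis is unchanged, for any fixed $\gamma>0$. The radius $\ell=10^7L$, and hence the stretch $3-1/(112\ell)$, depends only on $\kappa$. ∎

## 8 Conclusion and Open Problems

We have shown that the cost of going below stretch 3 is far smaller than the known tradeoffs suggested. Question 1 remains open, and dilation is exactly the obstacle.

**Observation 8.1.** Some constant stretch below 3 is computable in expected $\widetilde O(n^2)$ time if and only if, for some constant $\ell$, $\ell$-dilations of $n$ sets are computable in that time.

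*Proof.* Section 7 proves one direction. For the other, suppose that we can compute stretch $3-\varepsilon$. Give the edges of $H$ weight 1. For each set $T$, add a vertex $u_T$ joined to all of $T$ by edges of weight $w=\lceil3/\varepsilon\rceil$. Return
$$T'=\{v\in V(H):d[u_T,v]<3w\}.$$

A vertex of $\mathrm{ball}(T,1)$ has estimate at most $(3-\varepsilon)(w+1)<3w$. Conversely, a path from $u_T$ into $H$ uses an odd number of heavy edges. If its length is below $3w$, it uses only one, so $T'\subseteq\mathrm{ball}(T,2w)$. ∎

**Question 3.** Can dilations of constant radius be computed in $n^{2+o(1)}$ time unconditionally?

Our radius grows with $k$ only because the recursion has $k+3$ levels and the walk exploits expansion at just one of them. A single walk that exploits all levels together would answer this question.

**Question 4.** Can the method improve the runtime for small stretches, such as $2$ or $5/2$?

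This would require dilations of very small radius, which our constants do not provide.
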